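\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}

\title{The Range of Unbounded Random Taylor Series:\\
Random Signs and General Independent Coefficients}
\author{Claude}
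\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the values taken in the unit disk by a random Taylor series with
independent coefficients. For symmetric coefficients we prove a dichotomy:
either the series is almost surely continuous in the closed disk, or almost
surely it takes every complex value, infinitely often, near every point of the
unit circle. Nothing is assumed about the size or the regularity of the
coefficients. This answers a question of J.-P.~Kahane, and its version for
random signs, which was posed by Nishry and Paquette.

We then drop the symmetry. Unless the series is the sum of a non-random
function and a continuous one, its exceptional values form a set of Hausdorff
dimension zero, and under a mild non-degeneracy condition there are none.

The main tool is a `steering' lemma. It shows that a polynomial with random
signs approximates targets far outside its typical range, with an error much
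smaller than its standard deviation.
\end{abstract}

\section*{Introduction}

Which values does a `typical' analytic function in the unit disk take? One way
to give a meaning to this question, going back to Steinhaus and to Paley and
Zygmund, is to choose the Taylor coefficients independently at random. Such
series tend to obey all-or-nothing laws. For instance, Billard proved that a
series with symmetric coefficients which is almost surely (a.s.) bounded is
a.s.\ continuous up to the boundary. Kahane asked whether, at least for Gaussian
series, the only other possibility is that the range is the whole plane.

When the sum of the squares of the coefficients diverges, the answer is known to
be positive. The last step, the case of random signs, was made by Nazarov,
Nishry and Sodin \cite{NNS}, see also the thesis \cite{Ni}. What remains is the
class of unbounded series with square summable coefficients. These belong to the
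Hardy space $H^2$, so their Nevanlinna characteristic is bounded, and the usual
counting of values gives nothing. The purpose of this work is to settle this
case.

\section{Contents of this work}

Throughout, we consider a series
\begin{equation}\label{eq:F}
F(z)=\sum_{n\ge0}\zeta_nz^n
\end{equation}
with independent complex-valued coefficients, which converges a.s.\ in the unit
disk $\D$. We call $w\in\C$ an \emph{exceptional value} of an analytic function
$f$ in $\D$ if some point of the unit circle $\T$ has a neighborhood in which
the equation $f(z)=w$ has no solutions. Thus, $f$ has no exceptional values
exactly when, for every $w\in\C$, the solutions of $f(z)=w$ accumulate at every
point of $\T$.

We state our two theorems in this section. Both follow from a single result on
Rademacher series, which is described in Section~\ref{sec:main} together with
the background. The deduction is made in Section~\ref{sec:log}.
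Sections~\ref{sec:steer}--\ref{sec:end} contain the proof of that result, and
the last section lists some open problems.

\subsection{Kahane's dichotomy}

A random variable $\zeta$ is symmetric if $\zeta$ and $-\zeta$ have the same
distribution.

\begin{thm}\label{thm:sym}
Suppose that the coefficients in \eqref{eq:F} are symmetric. Then exactly one of
the following holds:
\begin{enumerate}
\item[(i)] a.s., $F$ extends continuously to the closed disk;
\item[(ii)] a.s., $F$ has no exceptional values. In particular, $F(\D)=\C$.
\end{enumerate}
\end{thm}

The null event in (ii) depends neither on the value nor on the boundary point.
For Rademacher and Gaussian series, the entropy criterion of Dudley, Fernique,
Marcus and Pisier \cite{MP} tells when (i) holds. Hence its failure is necessary
and sufficient for $F(\D)=\C$. For example, the series
\[
\sum_{n\ge2}\pm\frac{z^n}{\sqrt n\,\log^{\alpha}n}
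\]
is a.s.\ unbounded precisely when $\alpha\le1$ (\cite[Chapters 7 and 8]{Ka}).
So it maps the disk onto the plane precisely for these $\alpha$. The theorem
of \cite{NNS} covers $\alpha\le\frac12$.

\subsection{Coefficients without symmetry}

In general, unboundedness is not enough: the sum of $(1-z)^{-1}$ and a bounded
series omits a half-plane. The same issue appears in the theorem of
Ryll-Nardzewski on natural boundaries \cite{RN}, and the remedy is the same. One
has to allow the subtraction of a non-random function.

\begin{thm}\label{thm:gen}
Let the coefficients in \eqref{eq:F} be arbitrary independent random variables.
Suppose that there is no non-random analytic function $g$ in $\D$ such that
$F-g$ a.s.\ extends continuously to the closed disk.
\begin{enumerate}
\item[(i)] A.s., the set of exceptional values of $F$ has Hausdorff dimension
zero.
\item[(ii)] Suppose also that for some $\beta>0$ and all large $N$, at least
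$N^\beta$ of the indices $1\le n\le N$ satisfy
\begin{equation}\label{eq:nondeg}
\sup_{y\in\C}\PP\bigl(|\zeta_n-y|\le e^{-N}\bigr)\le1-\beta .
\end{equation}
Then, a.s., $F$ has no exceptional values.
\end{enumerate}
\end{thm}

\begin{rem}
The extra condition in (ii) holds whenever $\zeta_n=b_n+c_nY_n$, where $b_n,c_n$
are non-random, $|c_n|^{1/n}\to1$, and the $Y_n$ are independent copies of any
non-constant random variable.
\end{rem}

\subsection{Notation}

The letters $\PP$ and $\EE$ stand for probability and expectation, and
$\xi=(\xi_n)$ is a sequence of independent Rademacher variables (fair signs).
Probability measures are taken to be complete. Events of the form `there exists
$w$ such that\dots' will be projections of Borel sets, and are therefore
measurable. All subsets of $\T$ and functions on $\T$ are assumed measurable.

We write $\D(z,r)$ for an open disk, $m$ for the normalized Lebesgue measure on
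$\T$, and $\omega_z$ for the harmonic measure of $\D$ at $z$. The norm
$\|\cdot\|_\infty$ is the supremum over $\D$, and $x_+=\max(x,0)$. Unspecified
positive numerical constants are called $C$ and $c$. A subscript, as in
$C_\eta$, indicates dependence on a parameter.

\section{The Range Problem - Background and the Main Result}\label{sec:main}

\subsection{The result}

For an analytic function $f$ in $\D$, and for $0<\gamma\le1$, put
\[
\Xi_\gamma(\rho,w)=\int_\T\exp\Bigl(\bigl(\log^-|f(\rho t)-w|\bigr)^\gamma\Bigr)\dd m(t).
\]

\begin{defn}
The value $w$ is \emph{moderate} for $f$ if, for some $\gamma\in(0,1]$,
\[
\liminf_{N\to\infty}\,N\int_{1-1/N}^1\Xi_\gamma(\rho,w)\dd\rho<\infty .
\]
\end{defn}

Roughly speaking, $f$ is not extremely close to $w$ on a noticeable part of the
circle. The condition is preserved when $\gamma$ is decreased, and when $f$ and
$w$ are multiplied by the same non-zero constant.

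\begin{thm}\label{thm:main}
Let $X(z)=\sum_{n\ge0}\xi_na_nz^n$ be a Rademacher Taylor series which converges
in $\D$ and is a.s.\ unbounded there. Let $h$ be any non-random analytic
function in $\D$. Then, a.s., no moderate value of $F=h+X$ is exceptional.
\end{thm}

\subsection{Background}

The case $\sum|\zeta_n|^2=\infty$ has a long history. Offord \cite{Of} treated
Steinhaus series, and Kahane \cite{Ka} gave a different proof for Gaussian
series. For random signs, Murai, and then Jakob and Offord \cite{JO}, needed
growth conditions on the coefficients. These were removed in \cite{NNS}, by
means of the logarithmic integrability of Rademacher Fourier series. There it is
shown that the solutions of $F=w$ violate the Blaschke condition, which cannot
happen for a function in $H^2$.

In 1992 Kahane asked whether every Gaussian Taylor series is either continuous
in the closed disk or onto. The question is quoted in \cite[Section 1]{NP}, and
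its case of regular coefficients is among the open problems in \cite{NNS} and
\cite{Ni}. The model for it is Paley's conjecture, proved by Murai \cite{Mu}: an
unbounded Taylor series with Hadamard gaps takes every value infinitely often.

The closest earlier work is that of Nishry and Paquette \cite{NP}. They proved
that an unbounded complex Gaussian series is onto when the standard deviations
of its coefficients have the form $n^{-1/2}\Omega(\log n)$, with $\Omega$
regularly varying. For rotation invariant coefficients of arbitrary size they
proved that the range is dense. They asked whether an unbounded Rademacher
series with square summable coefficients is onto. Their covering proof compares
the series with a branching random walk, and begins by `homing' towards the
target value. We also begin by approaching the target. However, without
regularity there is no branching structure, and with random signs one cannot
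change direction by rotating the coefficients. So the mechanism has to be a
different one.

\subsection{The basic tools}

Besides standard facts on boundary values and on the non-tangential maximal
function (see \cite{Ga}), we use the following.

\subsubsection{Logarithmic integrability}
By \cite{NNS} (see also \cite[Theorem 5]{Ni}), if $f(t)=\sum\xi_nc_nt^n$ and
$\sigma^2=\sum|c_n|^2\in(0,\infty)$, then every set $A$ of positive measure with
respect to $\mu=\PP\times m$ satisfies
$\sigma^2\le\exp(C\log^6(2/\mu(A)))\int_A|f|^2\dd\mu$. Taking a sublevel set for
$A$ gives
\begin{equation}\label{eq:NNS}
(\PP\times m)\bigl\{|f|\le\sigma e^{-\lambda}\bigr\}\le2\exp(-c\lambda^{1/6}),
\qquad\lambda\ge0 .
\end{equation}

\subsubsection{Billard's theorem}
A Taylor series with independent symmetric coefficients which is a.s.\ bounded
in $\D$ a.s.\ extends continuously to the closed disk \cite[Chapter 5]{Ka}.

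\subsubsection{Concentration}
Let $(c_n)$ be a finite family with $\sum|c_n|^2\le V$, and put
$\operatorname{dist}(\xi,\xi')=\sum|c_n|\,|\xi_n-\xi_n'|$. If $A$ is a set of
sign sequences with $\PP(A)\ge e^{-K}$, then
\begin{equation}\label{eq:conc}
\PP\bigl(\operatorname{dist}(\xi,A)>3\sqrt{VK}\bigr)\le e^{-K}.
\end{equation}
Indeed, by the bounded differences inequality \cite{Mc},
$\operatorname{dist}(\xi,A)$ deviates from its mean by $s$, in a given
direction, with probability at most $e^{-s^2/(2V)}$. The lower tail shows that
the mean is at most $\sqrt{2VK}$, and the upper tail gives \eqref{eq:conc}. Note
that passing from $\xi'$ to $\xi$ changes every subsum of $\sum\xi_nc_nt^n$, at
every $t\in\T$, by at most $\operatorname{dist}(\xi,\xi')$.

\subsubsection{Two elementary estimates}
If $Y=\sum\xi_nc_n$ and $\sigma^2=\sum|c_n|^2$, then $\EE|Y|^4\le3\sigma^4$.
The Paley--Zygmund inequality gives $\PP(|Y|\ge\sigma/2)\ge\frac3{16}$, and by
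symmetry
\begin{equation}\label{eq:PZ}
\PP\bigl(|y+Y|\ge\sigma/2\bigr)\ge\tfrac3{32},\qquad y\in\C .
\end{equation}
Next, if each point of a set $T\subset\T$ is kept with probability at least
$\frac34$, then with probability at least $\frac12$ the points kept have measure
at least $\frac12m(T)$. We call this case of Markov's inequality the
\emph{halving estimate}.

\subsection{An overview of the proof of Theorem \ref{thm:main}}

The essential case is $\sum|a_n|^2<\infty$. We look for a point at which $F$ is
closer to $w$ than its nearby oscillation would permit for a function that omits
$w$.

\subsubsection{Steering}
Unboundedness is used only through a dual object: a sequence $(b_n)$ such that
$\sum|a_n|b_n$ is large, while the vector $(b_nt^n)$ is subgaussian as a
function of $t\in\T$. This is the easy half of Pisier's description of the dual
of the space of a.s.\ continuous random Fourier series \cite{Pi,MP}. We group
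the indices according to the size $2^l$ of the ratio $b_n/|a_n|$, and call $l$
the level. Note that this is not a grouping by frequency.

The Steering Lemma says that the terms of one level approximate any target in a
certain disk, on a subset of $\T$ whose measure we control. Its proof starts
with a second moment estimate, upgraded by concentration, a device familiar from
random graphs \cite{Fr}. This produces two subsums pointing in nearly
perpendicular directions. Multiplying their signs by independent biased signs
does not change the distribution, and realizes their real linear combinations.
That is our substitute for rotation invariance. Using the levels one after
another, we approach all the values in a fixed disk.

\subsubsection{From approximation to equality}
A counting argument then provides a set of low frequencies which steers with
high precision, together with higher frequencies which are `large' in one of
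three senses. If a single dyadic block has large variance, or can itself be
steered far, an omitted value contradicts Harnack's inequality. Otherwise, many
small coefficients carry a large total variance. In that case we use Jensen's
inequality, centered at the point we have found rather than at the origin,
together with logarithmic integrability.

\section{Logarithmic Integrability - Moderate Values}\label{sec:log}

\subsection{A local and uniform distribution inequality}

For a function $f$ on $\T$, put
$Q_f(z,\eps)=\sup_{w\in\C}\omega_z\{|f-w|<\eps\}$. The supremum can be taken
over rational $w$.

\begin{lem}\label{lem:small}
Let $f(t)=g(t)+\sum\xi_nc_nt^n$, where $g$ is non-random and
$\sum|c_n|^2<\infty$. Let $N\ge1$ and $r=1-1/N$. Suppose that there are $p\ge1$
disjoint groups of indices in $[N,\infty)$, on each of which
$\sum|c_n|^2\ge\sigma^2>0$. Then
\[
\EE\int_\T Q_f\bigl(rt,\sigma e^{-\lambda}\bigr)\dd m(t)
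\le C\exp(-c\lambda^{1/6})+Ce^{-cp},\qquad\lambda\ge0 .
\]
If $g=0$, the last term can be omitted.
\end{lem}

\begin{proof}
We may assume that $\lambda$ is large. Put $\eps=\sigma e^{-\lambda}$ and
$\tau=e^{-\lambda/2}$. Clearly,
\[
Q_f(z,\eps)^2\le(\omega_z\times\omega_z)\bigl\{(x,y):|f(x)-f(y)|<2\eps\bigr\}.
\]
Let $t$ be uniform on $\T$ and, given $t$, let $x,y$ be independent with law
$\omega_{rt}$. Then $x$ is uniform, and $s=y/x$ is independent of $x$ and has law
$\omega_{r^2}$. By the Cauchy--Schwarz inequality, the square of the quantity to
be estimated is at most
\[
\int_\T\pi(s)\dd\omega_{r^2}(s),\qquad\text{where}\quad
\pi(s)=(\PP\times m)\bigl\{(\xi,x):|f(sx)-f(x)|<2\eps\bigr\}.
\]
The random part of $f(sx)-f(x)$ is a Rademacher Fourier series in $x$ with
coefficients $c_n(s^n-1)$.

For $n\ge N$, the law of $s^n$ is $\omega_{r^{2n}}$. Its density is at most $2$,
since $r^{2n}\le e^{-2}$. So $|s^n-1|<\tau$ with probability at most $\tau$.
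Call a group good for $s$ if $\sum|c_n(s^n-1)|^2\ge\tau^2\sigma^2/2$ on it. By
Markov's inequality, each group is good with probability at least $1-2\tau$.
Hence, outside a set of $s$ of $\omega_{r^2}$-measure $4\tau$, at least $p/2$
groups are good. Fix such an $s$. If $g=0$, then \eqref{eq:NNS} gives
$\pi(s)\le C\exp(-c\lambda^{1/6})$, and we are done.

In general, let $\xi'$ be an independent copy of $\xi$. Another application of
the Cauchy--Schwarz inequality gives
\[
\pi(s)^2\le(\PP\times\PP\times m)
\Bigl\{\Bigl|\sum(\xi_n-\xi_n')c_n(s^n-1)x^n\Bigr|<4\eps\Bigr\}.
\]
Given the set $D=\{n:\xi_n\ne\xi_n'\}$, this is a Rademacher series with
coefficients $2c_n(s^n-1)$, $n\in D$. For each good group, $D$ captures at least
half of the sum $\sum|c_n(s^n-1)|^2$ with probability at least $\frac12$, and
these events are independent. So, outside an event of probability $2^{-p/2}$,
the norm of the series is at least $\tau\sigma$. Since
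$4\eps=4\tau\cdot\tau\sigma$, \eqref{eq:NNS} yields
$\pi(s)^2\le2^{-p/2}+C\exp(-c\lambda^{1/6})$.
\end{proof}

\subsection{Which values are moderate?}

\begin{lem}\label{lem:moderate}
(i) For every analytic function $f$ in $\D$, the values that are not moderate
form a set of Hausdorff dimension zero.

(ii) Let $F=h+X$ be as in Theorem~\ref{thm:main}. Suppose that either $h=0$, or,
for some $\beta>0$ and all large $N$,
\begin{equation}\label{eq:many}
\#\bigl\{1\le n\le N:|a_n|\ge e^{-2N}\bigr\}\ge N^\beta .
\end{equation}
Then, a.s., every value is moderate for $F$.
\end{lem}

\begin{proof}
(i) The set in question is Borel. If its dimension is positive, then by
Frostman's lemma \cite[Theorem 8.8]{Ma} it carries a probability measure $\nu$
with $\nu(\D(y,\eps))\le K\eps^\alpha$ for all $y,\eps$ and some $K,\alpha>0$.
Then $\int\exp\sqrt{\log^-|y-w|}\dd\nu(w)$ is bounded in $y$, and so
$\int\Xi_{1/2}(\rho,w)\dd\nu(w)$ is bounded in $\rho$. By Fatou's lemma,
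$\nu$-almost every value is moderate, a contradiction.

(ii) Let $\frac12\le\rho<1$. We apply Lemma~\ref{lem:small} to $F(\rho t)$, with
$r=0$. If $h=0$, we use a single index $n\ge1$ with $a_n\ne0$, and
$\sigma=2^{-n}|a_n|$. Otherwise we use the indices in \eqref{eq:many} as
one-element groups, with $\sigma=e^{-3N}$. In both cases there is $\gamma>0$
such that, for large $N$ and uniformly in $\rho$,
\[
\EE\sup_w\,m\bigl\{t:|F(\rho t)-w|<e^{-4N}\bigr\}\le C\exp(-cN^{2\gamma}).
\]
Multiplying by $\exp((4N+4)^\gamma)$ and summing over $N$, we see that
$\EE\sup_w\Xi_\gamma(\rho,w)$ is bounded in $\rho$. Fatou's lemma finishes the
proof.
\end{proof}

\subsection{Deduction of Theorems \ref{thm:sym} and \ref{thm:gen}}

We use the principle of reduction \cite[Section 1.7]{Ka}, that is, conditioning
on everything except a sequence of signs.

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Boundedness is a tail event. If $F$ is a.s.\ bounded, Billard's theorem gives
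(i). Otherwise $F$ is a.s.\ unbounded. Take $\xi$ independent of $(\zeta_n)$.
The series $\sum\xi_n\zeta_nz^n$ has the same law as $F$, so for almost every
realization of $(\zeta_n)$ it is an a.s.\ unbounded Rademacher series. By
Theorem~\ref{thm:main} and Lemma~\ref{lem:moderate}(ii) with $h=0$, it a.s.\ has
no exceptional values. Fubini's theorem gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
Let $F_1,F_2$ be independent copies of $F$. Put $h=(F_1+F_2)/2$, and let $a_n$
be the Taylor coefficients of $(F_1-F_2)/2$. Take $\xi$ independent of
$(F_1,F_2)$. The $n$th coefficient of $h+X$ is that of $F_1$ or that of $F_2$,
according to the sign $\xi_n$. So $h+X$ has the law of $F$. Also, $X$ has the law
of $(F_1-F_2)/2$.

If $F_1-F_2$ were a.s.\ bounded, it would be a.s.\ continuous in the closed
disk, and almost every realization of $F_2$ could serve as $g$. So it is a.s.\
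unbounded, and Theorem~\ref{thm:main} applies for almost every $(F_1,F_2)$.
Lemma~\ref{lem:moderate}(i) now gives part (i).

Each index satisfying \eqref{eq:nondeg} has $|a_n|>\frac12e^{-N}$ with
probability at least $\beta$, independently of the others. By Chernoff's bound
and the Borel--Cantelli lemma, \eqref{eq:many} holds a.s.\ for all large $N$,
with $\beta/2$ in place of $\beta$. Lemma~\ref{lem:moderate}(ii) gives part (ii).
\end{proof}

\subsection{A local Jensen-type inequality}

The last lemma of this section is not probabilistic.

\begin{lem}\label{lem:Jensen}
Let $t_0\in\T$, $0<d<\frac14$, and $I=\T\cap\D(t_0,2d)$. Let $f$ be analytic in
$\D$, with no zeros in $\D\cap\D(t_0,4d)$, and suppose that $0$ is a moderate
value of $f$, with exponent $\gamma$. Then $f$ has finite non-tangential limits
a.e.\ on $I$, and there is $K<\infty$ such that
\begin{gather}
\int_I\exp\bigl((\log^-|f|)^\gamma\bigr)\dd m\le K,\label{eq:tail}\\
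\log\frac\sigma{|f(z)|}\le\int_I\log^+\frac\sigma{|f|}\dd\omega_z+K,
\qquad z\in\D\cap\D(t_0,d),\quad0<\sigma\le1 .\label{eq:Jensen}
\end{gather}
\end{lem}

\begin{proof}
Since $0$ is moderate, $\log^-|f|$ is integrable over $\D$, and there are
$\rho_i\to1$ along which $\Xi_\gamma(\rho_i,0)$ is bounded. Take a smooth
function $0\le\chi\le1$, equal to $1$ on $\D(t_0,\frac32d)$ and supported in
$\D(t_0,2d)$. Let $z\in\D\cap\D(t_0,d)$, and let $G$ be the Green function of
$\D$ with pole at $z$. Suppose that $v\ge0$ is smooth and subharmonic near
$\overline\D\cap\operatorname{supp}\chi$. Then
\begin{align*}
v(z)&=\int_\T\chi v\dd\omega_z-\frac1{2\pi}\iint_\D G\,\Delta(\chi v)\\
&\le\int_Iv\dd\omega_z+\frac1{2\pi}\iint_\D v\,(2\nabla G\cdot\nabla\chi+G\Delta\chi)
\le\int_Iv\dd\omega_z+C_d\iint_{\D\cap\operatorname{supp}\chi}v .
\end{align*}
Here we dropped the term with $\Delta v$ and integrated the term with $\nabla v$
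by parts, using that $G=0$ on $\T$. By regularization, the inequality holds for
continuous subharmonic $v\ge0$. For large $i$ it applies to
$v(\cdot)=\log^+(\sigma/|f(\rho_i\,\cdot)|)$. This gives
\begin{equation}\label{eq:Jrho}
\log^+\frac\sigma{|f(\rho_iz)|}\le
\int_I\log^+\frac\sigma{|f(\rho_it)|}\dd\omega_z(t)+K,
\end{equation}
where $K$ does not depend on $i$, $z$, or $\sigma\le1$.

Take $\sigma=1$ and pass to a weak limit of the measures
$\log^-|f(\rho_it)|\dd m(t)$. We find that $\log^-|f|$ has a positive harmonic
majorant in $\D\cap\D(t_0,d)$. So $f$ is a quotient of bounded analytic
functions there, and has finite non-tangential limits a.e.\ on
$\T\cap\D(t_0,d)$. The same argument works around each point of $I$, with $d/2$
in place of $d$. Now \eqref{eq:tail} follows from Fatou's lemma, after
increasing $K$. Since the functions $\log^-|f(\rho_it)|$ are uniformly
integrable, \eqref{eq:Jrho} gives \eqref{eq:Jensen} in the limit.
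\end{proof}

\section{Proof of Theorem \ref{thm:main} - The Steering Lemma}\label{sec:steer}

\begin{defn}
Let $B$ be a finite set of positive integers. A family $(c_n)_{n\in B}$ is
\emph{subgaussian} if $|c_n|\le1$ and, for all complex numbers $x_n$,
\begin{equation}\label{eq:SG}
\int_\T\exp\Bigl(\Re\sum_{n\in B}x_nc_nt^n\Bigr)\dd m(t)\le
\exp\Bigl(\sum_{n\in B}|x_n|^2\Bigr).
\end{equation}
The \emph{energy} of a set $D\subset B$ is $\sum_{n\in D}|c_n|^2$.
\end{defn}

The property is preserved if the $c_n$ are replaced by numbers of smaller or
equal modulus. We write $P_D(t)=\sum_{n\in D}\xi_nc_nt^n$, and fix
$\delta=10^{-4}$ for the rest of the paper.

\begin{lem}[Steering Lemma]\label{lem:steer}
There is a numerical constant $E_0$ with the following property. Let
$(c_n)_{n\in B}$ be subgaussian, of total energy $E\ge E_0$. Let $T\subset\T$ and
$f\colon T\to\C$ be non-random, with $m(T)\ge e^{-\delta^4E}$ and
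$|f|\le\delta E/10$. Then, with probability at least $1-E^{-5}$,
\[
m\bigl\{t\in T:|P_B(t)-f(t)|\le E^{2/5}\bigr\}\ge e^{-E}.
\]
\end{lem}

The standard deviation of $P_B(t)$ is $E^{1/2}$. It will be essential that the
error is a smaller power of $E$. Throughout this section $E$ is assumed to be
large.

Put $\theta_1=1$ and $\theta_2=\mathrm i$. We say that two disjoint sets
$D_1,D_2\subset B$ form a \emph{$(v,\eps)$-frame at $t$} if
\[
|P_{D_\nu}(t)-\theta_\nu v|\le\eps v,\qquad\nu=1,2 .
\]

\subsection{Finding two frames}

Split $B$ into sets $B_1,B_2$ whose energies differ from $E/2$ by at most $1$,
and put $u=\delta E/4$.

\begin{claim}\label{cl:frame}
With probability at least $\frac12$, the sets $B_1,B_2$ form a
$(u,\frac1{50})$-frame on a subset of $T$ of measure at least $e^{-2E/3}$.
\end{claim}

\begin{proof}
Let $R_\nu(t)=\sum_{n\in B_\nu}c_n^2t^{2n}$. The map $t\mapsto t^2$ preserves
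$m$. So \eqref{eq:SG} gives $\int\exp(\Re(sR_\nu))\dd m\le e^{|s|^2E}$ for
$s\in\C$. Using the four coordinate directions, we get
$m\{|R_\nu|>E/1000\}\le4\exp(-E/(16\cdot10^6))$. Therefore the set
\[
T'=\bigl\{t\in T:|R_1(t)|,|R_2(t)|\le E/1000\bigr\}
\]
has measure at least $\frac12m(T)$.

For $n\in B_\nu$ put $y_n(t)=\delta\Re(\bar\theta_\nu c_nt^n)$, and let
\[
Z_t=\prod_{n\in B}\bigl(1+\xi_ny_n(t)\bigr).
\]
Under the probability measure $\PP_t=Z_t\,\PP$, the signs are independent with
means $y_n(t)$. Hence $P_{B_\nu}(t)$ has variance at most $E$, and mean
\[
\frac\delta2\,\theta_\nu\sum_{n\in B_\nu}|c_n|^2+\frac\delta2\,\bar\theta_\nu R_\nu(t).
\]
For $t\in T'$ this mean is within $\delta/2+u/500$ of $\theta_\nu u$. Also, the
$\PP_t$-mean of $Z_t$ is $\prod(1+y_n^2(t))\le e^{\delta^2E}$. Let $A_t$ be the
event that $B_1,B_2$ form a $(u,\frac1{100})$-frame at $t$, and that
$Z_t\le e^{E/2}$. By the inequalities of Chebyshev and Markov,
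$\PP_t(A_t)\ge\frac12$ for $t\in T'$.

Put $Z=\int_{T'}Z_t\mathbf 1_{A_t}\dd m(t)$. Then $\EE Z\ge\frac12m(T')$. Next,
\[
\EE(Z_tZ_s)=\prod\bigl(1+y_n(t)y_n(s)\bigr)\le\exp\sum y_n(t)y_n(s).
\]
We integrate this over all $s\in\T$, using \eqref{eq:SG} with
$x_n=\delta\bar\theta_\nu y_n(t)$ for $n\in B_\nu$, and then over $t\in T'$.
Since $\sum|x_n|^2\le\delta^4E$, we obtain $\EE Z^2\le m(T')e^{\delta^4E}$. By
the Paley--Zygmund inequality,
\[
\PP\bigl(Z\ge\tfrac14m(T')\bigr)\ge\tfrac1{16}m(T')e^{-\delta^4E}\ge e^{-3\delta^4E}.
\]
On this event, $B_1,B_2$ form a $(u,\frac1{100})$-frame on a subset of $T'$ of
measure at least $\frac14m(T')e^{-E/2}\ge e^{-2E/3}$. It remains to apply
\eqref{eq:conc} with $V=E$ and $K=3\delta^4E$, and to note that
$3\sqrt{VK}\le6\delta^2E\le u/100$.
\end{proof}

Inside this frame we now find a much smaller one, to be used for fine tuning.
Put $p=E^{-1/4}$ and $\mu_0=\frac12e^{-2E/3}$.

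\begin{claim}\label{cl:two}
There is a non-random partition $B=B'\cup B''$, with $B'$ of energy at most
$2E^{3/4}$, such that the following holds with probability at least $1-E^{-6}$.
On a subset of $T$ of measure at least $\mu_0$, the sets $B_\nu\cap B'$ form a
$(pu,\frac1{10})$-frame, and at the same time the sets $B_\nu\cap B''$ form a
$(u,\frac1{10})$-frame.
\end{claim}

\begin{proof}
Put each index into $B'$ with probability $p$, independently of each other and
of $\xi$. For fixed $\xi$ and $t$, the sum $P_{B_\nu\cap B'}(t)$ has mean
$pP_{B_\nu}(t)$ and variance at most $pE=o(p^2u^2)$. Hence, if $B_1,B_2$ form a
$(u,\frac1{50})$-frame at $t$, then with probability at least $\frac34$ the sets
$B_\nu\cap B'$ form a $(pu,\frac3{100})$-frame at $t$. By Claim~\ref{cl:frame}
and the halving estimate, with probability at least $\frac14$ both of these
frames occur together on a subset of $T$ of measure at least $\mu_0$.

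By Chebyshev's inequality, the energy of $B'$ exceeds $2pE$ with probability at
most $1/(pE)$. So we can fix $B'$, of energy at most $2pE$, for which the event
above has probability at least $\frac15$ with respect to $\xi$. Now apply
\eqref{eq:conc} with $V=E$ and $K=6\log E$. All the sums change by at most
$3\sqrt{6E\log E}=o(pu)$. Finally,
$P_{B_\nu\cap B''}=P_{B_\nu}-P_{B_\nu\cap B'}$, and $pu=o(u)$.
\end{proof}

\subsection{Using a frame}

\begin{claim}\label{cl:use}
Let $D_1,D_2\subset B$ be disjoint, and let $D=D_1\cup D_2$ have energy at most
$V$, where $V\ge1$. Let $0<v\le E$, and let $T^*\subset\T$ and
$f^*\colon T^*\to\C$ be non-random, with $|f^*|\le v/2$. Suppose that, with
probability at least $\frac12$, the sets $D_1,D_2$ form a
$(v,\frac1{10})$-frame on a subset of $T^*$ of measure at least $\mu$. Then, with
probability at least $1-E^{-6}$,
\[
m\bigl\{t\in T^*:|P_D(t)-f^*(t)|\le10\sqrt{V\log E}\bigr\}\ge\mu E^{-3}.
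\]
\end{claim}

\begin{proof}
For $\alpha\in\mathbb R^2$ write $P^\alpha=\alpha_1P_{D_1}+\alpha_2P_{D_2}$. At a
frame point, $|P^\alpha(t)|\ge0.85\,v|\alpha|$ for all $\alpha$. Hence
$f^*(t)=P^\alpha(t)$ for some $\alpha$ with $|\alpha|\le0.6$. Rounding $\alpha$
to the nearest point of $E^{-1}\Z^2\cap[-1,1]^2$ introduces an error of at most
$2$. This grid has at most $9E^2$ points. By the pigeonhole principle, applied
first to $t$ and then to $\xi$, there is a non-random $\alpha\in[-1,1]^2$ such
that, with probability at least $1/(18E^2)$,
\[
m\bigl\{t\in T^*:|P^\alpha(t)-f^*(t)|\le2\bigr\}\ge\mu/(9E^2).
\]

Let $\xi_n'$ be signs, independent of each other and of $\xi$, with mean
$\alpha_\nu$ for $n\in D_\nu$. For fixed $\xi$ and $t$, the sum
$\sum_{n\in D}\xi_n'\xi_nc_nt^n$ is within $2\sqrt V$ of its mean $P^\alpha(t)$
with probability at least $\frac34$. On the other hand, $(\xi_n'\xi_n)$ is again
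a Rademacher sequence. So the halving estimate shows that, with probability at
least $1/(36E^2)$,
\[
m\bigl\{t\in T^*:|P_D(t)-f^*(t)|\le4\sqrt V\bigr\}\ge\mu/(18E^2).
\]
Now apply \eqref{eq:conc} to the signs in $D$, with $K=6\log E$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:steer}]
First fix the signs in $B'$. Outside a set of these signs of probability
$2E^{-6}$, the event of Claim~\ref{cl:two} has conditional probability at least
$\frac12$. Apply Claim~\ref{cl:use} with $D_\nu=B_\nu\cap B''$, $v=u$, $V=E$ and
$f^*=f$, taking for $T^*$ the set of $t\in T$ where the sets $B_\nu\cap B'$ form a
$(pu,\frac1{10})$-frame. Note that $10\sqrt{E\log E}\le pu/2$. Thus, with
probability at least $1-3E^{-6}$, the small frame occurs on a subset of
\[
T^{**}=\bigl\{t\in T:|P_{B''}(t)-f(t)|\le pu/2\bigr\}
\]
of measure at least $\mu_0E^{-3}$.

Now fix the signs in $B''$ instead. Outside a set of probability $6E^{-6}$,
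Claim~\ref{cl:use} applies with $D_\nu=B_\nu\cap B'$, $v=pu$, $V=2E^{3/4}$, the
set $T^{**}$, and $f^*=f-P_{B''}$. So, with probability at least $1-7E^{-6}$, we
have
\[
|P_B-f|\le10\sqrt{2E^{3/4}\log E}\le E^{2/5}
\]
on a subset of $T$ of measure at least $\mu_0E^{-6}\ge e^{-E}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} - The Iterative Procedure}\label{sec:iter}

In this section $X=\sum\xi_na_nz^n$ is a.s.\ unbounded and $\sum|a_n|^2<\infty$.
We write $X_S(z)=\sum_{n\in S}\xi_na_nz^n$. The integer $j_0$ is a large
parameter.

\subsection{Levels and weights}

\begin{lem}\label{lem:weights}
For every $j_0$ there are an integer $k_0$, finite sets of indices
$\Lambda_1\subset[1,2^{k_0})$ and $\Lambda_2\subset[2^{k_0+j_0},\infty)$, and
integers $l(n)\ge j_0$ for $n\in\Lambda=\Lambda_1\cup\Lambda_2$, such that:
\begin{enumerate}
\item[(i)] the family $(2^{l(n)}a_n)_{n\in\Lambda}$ is subgaussian;
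\item[(ii)] the weight $W(S)=\sum_{n\in S}2^{l(n)}|a_n|^2$ satisfies
$\frac14\le W(\Lambda_\nu)\le1$ for $\nu=1,2$;
\item[(iii)] $\EE\|X_S\|_\infty\le8\pi$ for every $S\subset\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\phi_n$ be independent and uniform on $\T$. For a finite set $D$ of positive
integers put
\[
\fm(D)=\EE\max_{t\in\T}\Re\sum_{n\in D}\phi_n|a_n|t^n .
\]
The maximum is non-negative, so the four coordinate directions give
$\EE\|\sum_D\phi_na_nz^n\|_\infty\le4\fm(D)$. If we realize $\xi_n$ as the sign
of $\Re\phi_n$, then $\EE(\phi_n\mid\xi_n)=\frac2\pi\xi_n$. Conditioning on
$(\xi_n)_{n\in S}$ and using convexity, we get
\begin{equation}\label{eq:contr}
\EE\|X_S\|_\infty\le2\pi\,\fm(D),\qquad S\subset D .
\end{equation}
For each $N\ge1$, the numbers $\fm([N,N'])$ are unbounded as $N'\to\infty$.
Otherwise, \eqref{eq:contr} and Fatou's lemma would make $X$ a.s.\ bounded.
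Adding an index $n$ changes $\fm$ by at most $|a_n|$. So we can choose intervals
$D_1\subset[1,2^{k_0})$ and $D_2\subset[2^{k_0+j_0},\infty)$ with
\[
1\le\fm(D_\nu)\le2,\qquad\sum_{n\in D_\nu}|a_n|^2\le2^{-j_0-2}.
\]
We will take $\Lambda_\nu\subset D_\nu$. Since $\fm$ is subadditive, (iii)
follows from \eqref{eq:contr}.

Let $\tau$ be a measurably chosen point at which the maximum defining
$\fm(D_\nu)$ is attained. For $n\in D_\nu$ put $\beta_n=\EE(\phi_n\tau^n)$. Then
$|\beta_n|\le1$ and $\sum_{D_\nu}|a_n||\beta_n|\ge1$. By convexity and the
rotation invariance of $m$,
\[
\int_\T\exp\Bigl(\Re\sum_{D_\nu}x_n\beta_nt^n\Bigr)\dd m
\le\EE\int_\T\exp\Bigl(\Re\sum_{D_\nu}x_n\phi_nt^n\Bigr)\dd m
\le\exp\Bigl(\frac14\sum_{D_\nu}|x_n|^2\Bigr).
\]
By the Cauchy--Schwarz inequality, $(\beta_n)_{n\in D_1\cup D_2}$ is subgaussian.

Choose $0\le b_n\le|\beta_n|$ with $\sum_{D_\nu}|a_n|b_n=1$. Discard the indices
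with $a_nb_n=0$, and put $l(n)=\lfloor\log_2(b_n/|a_n|)\rfloor$ for the others.
The weight of what is left of $D_\nu$ lies between $\frac12$ and $1$. The indices
with $l(n)<j_0$ contribute at most $\frac14$ to it, and we discard them too.
\end{proof}

We call $l(n)$ the \emph{level} of $n$. For $S\subset\Lambda$ put
$W_l(S)=W(\{n\in S:l(n)\ge l\})$.

\begin{defn}
Let $j\ge j_0$. A set $S\subset\Lambda$ is \emph{$j$-admissible} if
$W(S)\ge\frac15$ and $W_l(S)\ge l^{-3}$ for $j_0\le l\le j$.
\end{defn}

Since all levels are at least $j_0$, the last inequality then holds for all
$2\le l\le j$.

\subsection{Approaching all the values in a disk}

Put $R=\delta^{-4}$ and $\kappa=\delta/(1000R^2)$.

\begin{prop}\label{prop:iter}
Let $0<\eta<1$, and let $j_0$ be large enough in terms of $\eta$. Let $S$ be
$j$-admissible. Let $T\subset\T$ and $H\colon T\to\C$ be non-random, with
$m(T)\ge\eta$ and $|H|\le2\kappa$. Put
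\[
T(w)=\bigl\{t\in T:|H(t)+X_S(t)-w|\le2^{-0.55j}\bigr\}.
\]

(i) With probability at least $1-\eta$,
\[
m(T(w))\ge\exp\Bigl(-\sum_{n\in S}4^{l(n)}|a_n|^2\Bigr)\qquad
\text{for all }|w|\le\kappa .
\]

(ii) Let $S'\subset\Lambda\setminus S$ have all its levels at least $j$, and
$W(S')\ge2^{-j/4}$. Let $0<r<1$ satisfy $r^n\ge\frac12$ for $n\in S'$, and let
$v\colon T\to\C$ be non-random, with $|v|\le\kappa W(S')$. Then, with
probability at least $1-\eta$, each of the sets $T(w)$, $|w|\le\kappa$, contains
a point $t$ with $|X_{S'}(rt)-v(t)|\le2^{-j/4}$.
\end{prop}

\begin{proof}
We prove both parts together; in part (i) everything that concerns $S'$ is to be
ignored. We first choose a large integer $i_0$ in terms of $\eta$, and then
choose $j_0$ large in terms of $i_0$.

\medskip\noindent\emph{Classes.}
Let $S^l$ be the part of $S$ of level $l$, and put $E(l)=2^lW(S^l)$. For each
even $i>i_0$, consider the levels with $R^i\le E(l)<R^{i+2}$. If there are none,
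put $B_i=\emptyset$ and $g_i=0$. Otherwise take the smallest such $l$, and put
\[
B_i=S^l,\qquad\theta=\bigl(R^i/E(l)\bigr)^{1/2}\le1,\qquad
g_i=\theta W(S^l)=2^{-l}R^i/\theta .
\]
Then $2^{-l}R^i\le g_i\le2$. The family $c_n=\theta2^la_n$, $n\in B_i$, is
subgaussian with energy $R^i$, and $X_{B_i}=g_iR^{-i}P_{B_i}$. So the Steering
Lemma takes the following form.
\begin{quote}
$(\star)$ Suppose we are given a set of measure at least $\exp(-R^{i-1})$, and a
target function on it of modulus at most $\delta g_i/10$. Then, with probability
at least $1-R^{-5i}$, $X_{B_i}$ is within $2R^{-3i/5}$ of the target on a subset
of measure at least $\exp(-R^i)$.
\end{quote}
This is trivially true for an empty class as well.

The levels with $R^i\le E(l)<R^{i+2}$ have total weight at most $2R^2g_i$, as
one sees by summing a geometric series. Similarly, for any $l$, the levels
$l'\ge l$ with $E(l')<R^{i+2}$ have total weight at most $2^{1-l}R^{i+2}$.
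Therefore, for every $i\ge i_0$ and every $l$,
\begin{equation}\label{eq:gain}
\Gamma_i:=\sum_{i'>i,\ i'\text{ even}}g_{i'}\ge
\frac1{2R^2}\bigl(W_l(S)-2^{1-l}R^{i+2}\bigr).
\end{equation}

Let $i_1\ge i_0$ be the least integer with $R^{i_1}\ge2^{j/2}$. For odd $i>i_1$
we define $B_i\subset S'$ and $g_i$ in the same way, with the same levels but with
the coefficients $a_nr^n$ in place of $a_n$. The other odd classes are empty.
Then $(\star)$ holds for $X_{B_i}(rt)$. The analog of \eqref{eq:gain}, with
$l=j$, reads
\[
\sum_{i\text{ odd}}g_i\ge\frac1{2R^2}\Bigl(\frac14W(S')-2^{1-j}R^{i_1+2}\Bigr)
\ge\frac{W(S')}{10R^2}.
\]
So we can write $v=\sum_{i\text{ odd}}v_i$ with $|v_i|\le\delta g_i/10$.

\medskip\noindent\emph{The unused terms.}
Let $Y$ and $Y'$ be the sums of the terms of $X_S$ and $X_{S'}$ that belong to no
class. We fix their signs. Their squared $H^2$-norms are at most $2^{1-j_0}$ and
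$2^{1-j}$. By Chebyshev's inequality, the set
\[
T_{i_0}=\bigl\{t\in T:|Y(t)|\le\kappa,\ |Y'(rt)|\le2^{-j/3}\bigr\}
\]
has measure at least $\eta/2\ge\exp(-R^{i_0})$. Put $H_{i_0}=H+Y$ and
$\eps_{i_0}=4\kappa$.

\medskip\noindent\emph{The induction.}
Let $i^*$ be the index of the last non-empty class. For even $i\in(i_0,i^*]$ put
\[
H_i=H_{i-1}+X_{B_i},\qquad T_i=T_{i-1},\qquad
\eps_i=(\eps_{i-1}-\delta g_i/10)_++3R^{-3i/5}.
\]
For odd $i$ put $H_i=H_{i-1}$, $\eps_i=\eps_{i-1}+3R^{-3i/5}$, and
\[
T_i=\bigl\{t\in T_{i-1}:|X_{B_i}(rt)-v_i(t)|\le2R^{-3i/5}\bigr\}.
\]
We claim that, with probability at least $1-\eta$, for all $i_0\le i\le i^*$,
\begin{equation}\label{eq:ind}
m\bigl\{t\in T_i:|H_i(t)-w|\le\eps_i\bigr\}\ge\exp(-R^i)\qquad
\text{for all }|w|\le\kappa .
\end{equation}
This is clear for $i=i_0$. Suppose that it holds for $i-1$, and fix the signs in
the previous classes. Take an $R^{-i}$-net in the disk $\{|w|\le\kappa\}$, with
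at most $9R^{2i}$ points. For each $w$ in the net, apply $(\star)$ on the set
$\{t\in T_{i-1}:|H_{i-1}(t)-w|\le\eps_{i-1}\}$. For odd $i$ the target is $v_i$.
For even $i$ it is the point of the disk $\{|y|\le\delta g_i/10\}$ nearest to
$w-H_{i-1}(t)$. This gives \eqref{eq:ind}, outside an event of probability
$9R^{-3i}$. The sum of these probabilities is less than $\eta$.

\medskip\noindent\emph{The final error.}
Let $\Pi_i=\sum_{i'\ge i}3R^{-3i'/5}\le4R^{-3i/5}$. Looking at the last step, if
any, at which the positive part in the recursion vanishes, we get
\[
\eps_{i^*}\le\max\Bigl\{4\kappa+\Pi_{i_0}-\frac\delta{10}\Gamma_{i_0},\
\max_{i_0<i\le i^*}\Bigl(\Pi_i-\frac\delta{10}\Gamma_i\Bigr)\Bigr\}.
\]
By \eqref{eq:gain} with $l=j_0$, we have $\Gamma_{i_0}\ge1/(20R^2)$. That is,
$\delta\Gamma_{i_0}/10\ge5\kappa$, and the first term is negative. For $i>i_0$
take $l=\lceil1.05\,i\log_2R\rceil$. If $l\le j$, then admissibility and
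\eqref{eq:gain} give
\[
\frac\delta{10}\Gamma_i\ge\frac\delta{20R^2}\bigl(l^{-3}-2R^{2-0.05i}\bigr)>\Pi_i,
\]
because $i_0$ is large. If $l>j$, then
$\Pi_i\le4\cdot2^{-0.6j/1.05}\le2^{-0.55j}$. Thus $\eps_{i^*}\le2^{-0.55j}$.

Since $H_{i^*}=H+X_S$, the set in \eqref{eq:ind} with $i=i^*$ is contained in
$T(w)$. In part (i) we have $R^{i^*}\le\sum_S4^{l(n)}|a_n|^2$, which gives the
bound on the measure. In part (ii), every $t\in T_{i^*}$ satisfies
\[
|X_{S'}(rt)-v(t)|\le2^{-j/3}+\sum_{i>i_1}2R^{-3i/5}\le2^{-j/4}.\qedhere
\]
\end{proof}

\subsection{Choosing the scale}

So far the sizes of the frequencies have played no role. We now need an
admissible set which lies well below a substantial part of the series. For the
dyadic blocks put
\[
s_k^2=\sum_{2^k\le n<2^{k+1}}|a_n|^2,\qquad
G_k=W\bigl(\Lambda\cap[2^k,2^{k+1})\bigr).
\]

\begin{lem}\label{lem:select}
If $j_0$ is large enough, there are integers $j\ge j_0$ and $k$, and a
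$j$-admissible set $S$, for which one of the following holds:
\begin{enumerate}
\item[(A)] $S\subset[1,2^{k-j})$ and $s_k\ge2^{-0.54j}$;
\item[(B)] $S\subset[1,2^{k-j})$, $s_k<2^{-0.54j}$, and $G_k\ge j^{-10}$;
\item[(C)] $S\subset[1,2^{k-j^8})$, all levels in $S$ are at most $j$, and
\[
\sup_{n\ge2^k}|a_n|\le2^{-0.54j},\qquad\sum_{n\ge2^k}|a_n|^2\ge2^{-1.05j}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
For $k\ge k_0$ let $\Lambda(k)=\Lambda\cap[1,2^k)$; this set contains
$\Lambda_1$. Let $J(k)$ be the largest $j$ such that
$W_l(\Lambda(k))\ge l^{-2}$ for all $j_0\le l\le j$. The function $J$ is
non-decreasing and bounded, $J(k)\ge j_0$, and
\begin{equation}\label{eq:J}
W_{J(k)+1}(\Lambda(k))<(J(k)+1)^{-2}.
\end{equation}
Put $S(k)=\{n\in\Lambda(k):l(n)\le J(k)\}$. By \eqref{eq:J}, and since
$l^{-2}-(l+1)^{-2}\ge l^{-3}$ for $l\ge2$, the set $S(k)$ is $j$-admissible for
every $j_0\le j\le J(k)$. For $j_0\le j\le\max J$, let $k_j$ be the least
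$k\ge k_0$ with $J(k)\ge j$. In particular, $k_{j_0}=k_0$.

Suppose that the lemma fails. Testing (A) and (B) with $S(k_j)$, we find that
\begin{equation}\label{eq:AB}
s_k<2^{-0.54j},\quad G_k<j^{-10},\qquad\text{whenever }k\ge k_j+j .
\end{equation}
If $j$ is a value of $J$, then $J(k_j)=j$. Testing (C) with $S(k_j)$ and using
\eqref{eq:AB}, we get for such $j$
\begin{equation}\label{eq:C}
\sum_{n\ge2^{k_j+j^8}}|a_n|^2<2^{-1.05j}.
\end{equation}

We show that the weight of $\Lambda_2$ is then too small. To each
$n\in\Lambda_2$ attach the integer $k\ge k_0+j_0$ with $2^k\le n<2^{k+1}$, and the
integer $j=J(k+1)$. Note that $k_j\le k+1$. There are three kinds of indices.

First, those with $l(n)>j$. For a given $j$, they all lie in a single set
$\Lambda(k')$ with $J(k')=j$. By \eqref{eq:J}, their weight is less than
$j^{-2}$.

Second, those with $l(n)\le j$ and $k\ge k_j+j^8$. For a given $j$, their weight
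is at most $2^j\cdot2^{-1.05j}$, by \eqref{eq:C}.

The remaining indices have $k_j-1\le k<k_j+j^8$. Let $i\ge j_0$ be the largest
integer for which $k_i$ is defined and $k_i+i\le k$. By \eqref{eq:AB},
$G_k<i^{-10}$. If $j\le i$, then $k_i\le k<k_i+i^8$. If $j>i$, then
$k_{i+1}-1\le k\le k_{i+1}+i$. Thus, at most $i^8+i+2\le2i^8$ values of $k$
correspond to a given $i$, and their blocks have total weight at most $2i^{-2}$.

Altogether,
\[
\frac14\le W(\Lambda_2)\le\sum_{j\ge j_0}\bigl(3j^{-2}+2^{-0.05j}\bigr),
\]
which is false for large $j_0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} - Excluding an Omitted Value}\label{sec:end}

\subsection{Preliminary reductions}

Suppose that Theorem~\ref{thm:main} is false. It suffices to consider countably
many neighborhoods. So there are non-random $t_0\in\T$ and $0<d<\frac14$ such
that, with positive probability, $F$ omits a moderate value $w$ in
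$U=\D\cap\D(t_0,4d)$. Put
\[
I=\T\cap\D(t_0,2d),\qquad I'=\T\cap\D(t_0,d/2),\qquad\eta=m(I')/100 .
\]

\subsubsection{Square summability}
By Lemma~\ref{lem:Jensen}, with positive probability $F$ has finite
non-tangential limits a.e.\ on $I$. Hence, for some $t\in I$, the limit of
$F(rt)$ as $r\to1$ exists with positive probability. This is a tail event, so its
probability is one. Replacing $\xi$ by $-\xi$ and subtracting, we see that
$X(rt)$ converges a.s. By \eqref{eq:PZ}, its variance stays bounded. Thus
$\sum|a_n|^2<\infty$. Consequently $X\in H^2$, and $h=F-X$ has finite
non-tangential limits a.e.\ on $I$.

\subsubsection{Normalization}
Let $f^*(t)$ be the supremum of $|f|$ over the Stolz region
$\bigcup_{0\le r<1}\D(rt,\frac12(1-r))$. Then $h^*<\infty$ a.e.\ on $I$. By the
maximal theorem, $\int((X-X_S)^*)^2\dd m\le C\sum|a_n|^2$ for every set $S$ and
every choice of signs. Multiplying $F$ by a small constant, we may therefore
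assume that the set
\begin{equation}\label{eq:tame}
I_S=\bigl\{t\in I':(F-X_S)^*(t)\le\kappa\bigr\}
\quad\text{has measure at least }\tfrac{63}{64}m(I'),
\end{equation}
for every $S$ and every choice of signs. We may also assume that, with positive
probability, there is an omitted moderate value with $|w|\le\kappa$.

By Lemma~\ref{lem:Jensen} there are non-random $\gamma$ and $K$ for which the
following event $\cA$ has positive probability:
\begin{quote}
there is $w$, with $|w|\le\kappa$, such that $f=F-w$ has no zeros in $U$ and
satisfies \eqref{eq:tail} and \eqref{eq:Jensen}.
\end{quote}
By the martingale convergence theorem, we can fix finitely many signs so that the
conditional probability of $\cA$ exceeds $1-\eta$. We move the corresponding
terms from $X$ to $h$. This affects neither \eqref{eq:tame} nor the unboundedness
of $X$. So from now on
\[
\PP(\cA)>1-\eta .
\]

\subsubsection{Choice of the parameters}
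We now take $j_0$ large in terms of $d,\eta,\gamma,K$, and apply
Lemmas~\ref{lem:weights} and \ref{lem:select}. They provide non-random $j$, $k$
and $S$, with $k>j\ge j_0$. We will apply Proposition~\ref{prop:iter}
conditionally on the signs outside $S$ (outside $S\cup S'$ in Case (B)).

Put $K_1=8\pi/\eta$ and $K_2=2K_1+3$. With probability at least $1-\eta$,
\begin{equation}\label{eq:sup}
\|X_S\|_\infty\le K_1 .
\end{equation}
By Bernstein's inequality, \eqref{eq:sup} implies
$\|X_S'\|_\infty\le K_12^{k-j}$, and in Case (C) it implies
$\|X_S'\|_\infty\le K_12^{k-j^8}$.

Finally, if $0<|f|<K_2$ in the disk $\D(rt,\frac12(1-r))$, then $\log(K_2/f)$
has positive real part there. Harnack's inequality gives
\begin{equation}\label{eq:Harnack}
(1-r)|f'(rt)|\le4|f(rt)|\log\frac{K_2}{|f(rt)|}.
\end{equation}
All the radii used below satisfy $1-r<d/2$. So, for $t\in I'$, this disk lies in
$U$, and its center lies in $\D(t_0,d)$.

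\subsection{Case (A): a block with large variance}

Put $r=1-2^{-k-2}$ and $H=F-X_S$. For $2^k\le n<2^{k+1}$ we have
$r^n\ge\frac12$ and $(1-r)nr^{n-1}\ge\frac18$. By \eqref{eq:PZ}, for each $t$ the
inequality
\begin{equation}\label{eq:deriv}
(1-r)|H'(rt)|\ge s_k/16
\end{equation}
holds with probability at least $\frac3{32}$. Hence, with probability at least
$\frac1{16}$, it holds on a subset of $I'$ of measure at least
$\frac1{32}m(I')$. In that case, by \eqref{eq:tame}, the set $T$ of points
$t\in I_S$ which satisfy \eqref{eq:deriv} has measure at least $\eta$. This set
does not depend on the signs in $S$. We apply Proposition~\ref{prop:iter}(i) to
$T$ and the function $t\mapsto H(rt)$.

With probability at least $\frac1{16}-3\eta>0$, its conclusion holds together
with \eqref{eq:sup} and $\cA$. Let $w$ be the value provided by $\cA$, let
$f=F-w$, and take $t\in T(w)$. Then $f^*(t)<K_2$, and
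\[
|f(rt)|\le2^{-0.55j}+K_12^{-j},\qquad
(1-r)|f'(rt)|\ge\tfrac1{16}2^{-0.54j}-K_12^{-j}.
\]
Now \eqref{eq:Harnack} gives $2^{-0.54j}\le C_\eta\,j\,2^{-0.55j}$, which is
false for large $j$.

\subsection{Case (B): a block with large weight}

Let $S'$ be the set of indices in $\Lambda\cap[2^k,2^{k+1})$ whose level is at
least $j$. The other indices of this block have weight at most
$2^js_k^2\le2^{-0.08j}$. So $W(S')\ge\frac12j^{-10}$. Put
\[
H=F-X_S-X_{S'},\qquad r=1-2^{-k-2},\qquad r'=1-2^{-k}\log^2j .
\]
On $T=I_{S\cup S'}$ define $v(t)=\pm\frac12\kappa W(S')$, choosing the sign so
that
\begin{equation}\label{eq:jump}
|H(rt)-H(r't)+v(t)|\ge\tfrac12\kappa W(S').
\end{equation}
We apply Proposition~\ref{prop:iter}(ii) to the function $t\mapsto H(rt)+v(t)$,
whose modulus is at most $2\kappa$.

With probability at least $1-4\eta$, its conclusion holds together with
\eqref{eq:sup}, the bound $\|X_{S'}\|_\infty\le K_1$, and $\cA$. Let $w$ be the
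value provided by $\cA$, let $f=F-w$, and let $t$ be the point provided by the
proposition. Then $f^*(t)<K_2$, and
\[
|f(rt)|\le2^{-0.55j}+K_12^{-j}+2^{-j/4}\le2\cdot2^{-j/4}.
\]
On the other hand, $|X_S(rt)-X_S(r't)|\le K_12^{-j}\log^2j$, and the Schwarz
lemma gives
\[
|X_{S'}(r't)|\le K_1(r')^{2^k}\le K_1e^{-\log^2j}.
\]
So $f(rt)-f(r't)$ differs from $H(rt)-H(r't)+v(t)$ by $o(j^{-10})$. By
\eqref{eq:jump}, we get $|f(r't)|\ge j^{-11}$.

By \eqref{eq:Harnack}, the function $\varphi(x)=\log(K_2/|f(xt)|)$ satisfies
$|\varphi'(x)|\le4\varphi(x)/(1-x)$ on $[r',r]$. Therefore
\[
cj\le\varphi(r)\le\Bigl(\frac{1-r'}{1-r}\Bigr)^4\varphi(r')\le C_\eta\log^9j,
\]
which is false for large $j$.

\subsection{Case (C): many small coefficients}

Put
\[
r=1-2^{-k},\qquad L=j^8,\qquad\sigma=2^{-0.53j},\qquad H=F-X_S .
\]
We use the same letters for boundary values, setting $h=0$ on $\T\setminus I$.

\subsubsection{Selecting the points}
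By (C), we can form at least $\frac122^{0.01j}-1\ge L$ disjoint groups of
indices in $[2^k,\infty)$, each with $\sigma^2\le\sum|a_n|^2\le2\sigma^2$. Put
\[
\Phi(t)=\sum_{\lambda=0}^{L}\exp(\lambda^{1/7})\,Q_H\bigl(rt,\sigma e^{-\lambda}\bigr).
\]
Lemma~\ref{lem:small}, with $N=2^k$ and $p=L$, gives $\EE\int\Phi\dd m\le C_0$,
with a numerical constant $C_0$. So, with probability at least $1-\eta$, the set
\[
T=\bigl\{t\in I_S:\Phi(t)\le C_0\eta^{-2}\bigr\}
\]
has measure at least $\eta$. This set does not depend on the signs in $S$. We
apply Proposition~\ref{prop:iter}(i) to $T$ and the function $t\mapsto H(rt)$.

With probability at least $1-4\eta$, its conclusion holds together with
\eqref{eq:sup} and $\cA$. Let $w$ be the value provided by $\cA$, and let
$f=F-w$. Since all levels in $S$ are at most $j$, and $W(S)\le2$, we have
\begin{equation}\label{eq:close}
m(T(w))\ge\exp(-2^{j+1}),\qquad|f(rt)|\le2\cdot2^{-0.55j}\quad\text{for }t\in T(w).
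\end{equation}
Let $\psi=\log^+(\sigma/|f|)$ on $I$, and $\psi=0$ on the rest of $\T$. We will
find $t\in T(w)$ for which $\int\psi\dd\omega_{rt}$ is bounded. To this end we
cut $\psi$ at the height $M=4^{j/\gamma}$.

\subsubsection{The part above $M$}
By \eqref{eq:tail}, $m\{\psi>\lambda\}\le K\exp(-\lambda^\gamma)$. The average of
the measures $\omega_{rt}$ over $t\in\T$ is $m$. Hence
\[
\int_\T\Bigl(\int(\psi-M)_+\dd\omega_{rt}\Bigr)\dd m(t)
\le K\int_M^\infty e^{-\lambda^\gamma}\dd\lambda
\le\exp\bigl(-\tfrac12\,4^j\bigr)<m(T(w)).
\]
So there is $t\in T(w)$ with $\int(\psi-M)_+\dd\omega_{rt}\le1$. We fix this
point.

\subsubsection{The part below $M$}
The points $x\in\T$ with $|x-t|>2^{L/2}(1-r)$ have $\omega_{rt}$-measure at most
$C2^{-L/2}$. At all other points,
\[
|X_S(x)-X_S(t)|\le K_12^{-L/2}\le\sigma e^{-L/4}.
\]
Let $\lambda$ be an integer, $1\le\lambda\le L/4$. If $\psi(x)>\lambda$ at one of
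the latter points, then $|H(x)-(w-X_S(t))|<2\sigma e^{-\lambda}$. Since $t\in T$,
it follows that
\[
\omega_{rt}\{\psi>\lambda\}\le Q_H\bigl(rt,\sigma e^{1-\lambda}\bigr)+C2^{-L/2}
\le C_\eta\exp(-\lambda^{1/7}).
\]
Consequently,
\[
\int\min(\psi,M)\dd\omega_{rt}\le
C_\eta+C_\eta\,4^{j/\gamma}\exp\bigl(-\lfloor j^8/4\rfloor^{1/7}\bigr)\le C_\eta,
\]
where the last step uses that $j_0$ is large in terms of $\gamma$.

\subsubsection{End of the proof}
We insert these two estimates and \eqref{eq:close} into \eqref{eq:Jensen}, at
$z=rt$. This gives
\[
(0.02j-1)\log2\le\log\frac\sigma{|f(rt)|}\le C_\eta+1+K,
\]
which is false for large $j$. All three cases of Lemma~\ref{lem:select} are thus
impossible. This proves Theorem~\ref{thm:main}, and with it
Theorems~\ref{thm:sym} and \ref{thm:gen}.\qed

\section{Some open problems}

Theorem~\ref{thm:gen} leaves one case unsettled: coefficients which are not
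symmetric, and very few of which are appreciably random. There we cannot rule
out an omitted value which is not moderate.

\begin{problem}
Does Theorem~\ref{thm:gen}(ii) hold without the condition \eqref{eq:nondeg}?
Equivalently, can the word `moderate' be removed from Theorem~\ref{thm:main}?
\end{problem}

Our proof is by contradiction, and it does not count the solutions that it
produces.

\begin{problem}
Let $F$ be an unbounded Rademacher series with $\sum|a_n|^2<\infty$. How fast, in
terms of the sequence $(a_n)$, does the number of solutions of $F(z)=w$ in
$\{|z|\le r\}$ grow as $r\to1$? How much can this rate depend on $w$?
\end{problem}

\end{document}
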